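\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\def\CF{\mathcal F}\def\CI{\mathcal I}\def\CJ{\mathcal J}
\def\CB{\mathcal B}\def\CN{\mathcal N}\def\CL{\mathcal L}
\def\CH{\mathcal H}\def\CE{\mathcal E}\def\CC{\mathcal C}
\def\fm{\mathfrak m}\def\fa{\mathfrak a}\def\fc{\mathfrak c}\def\fp{\mathfrak p}
\def\la{\lambda}
\def\hC{\widehat C}\def\hF{\widehat{\mathcal F}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Inn}{Inn}

\begin{document}

\title[Representability of relatively free affine Jordan algebras]
{Representability of relatively free affine Jordan algebras}
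\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kemer proved that an affine associative PI-algebra over an infinite field has the same identities as some finite dimensional algebra. For Jordan algebras the corresponding question has remained open even in characteristic $0$, where Vais and Zelmanov established the finite basis property in 1989.

We answer it over every infinite field of characteristic $\ne2$: each affine Jordan PI-algebra is PI-equivalent to a finite dimensional Jordan algebra. Hence relatively free affine Jordan PI-algebras are representable. We also prove that they satisfy the ascending chain condition on T-ideals, which is new in positive characteristic, and that their Hilbert series are rational.

The known obstacle was the lack of a Jordan version of Lewin's theorem. We apply Lewin's theorem to the multiplication envelope instead, and develop hiking for the resulting triangular representations, which need not be Jordan modules. The argument is the same in all characteristics.
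\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The object of this paper is Theorem~\ref{main}, the Jordan analog of Kemer's representability theorem. Our starting point is the work of Kanel-Belov, Rowen and Vishne \cite{BRV}, who prove representability of relatively free affine associative PI-algebras, and record the Jordan case as open.

An associative proof begins by covering the given algebra by a representable one, using Lewin's theorem. One then makes substitutions in an identity (``hiking'') until its consequences absorb characteristic coefficients, and applies Shirshov's theorem. For Jordan algebras the very first step was unavailable, cf.~\cite[Remark~1.4]{BRV}. We do not begin with a Jordan cover. Our proof has the following ingredients.

\begin{itemize}
\item By a theorem of Medvedev, the multiplication envelope of an affine Jordan PI-algebra is an affine associative PI-algebra. We cover this envelope by triangular representations. Their diagonal blocks are Jordan modules, but the ``arrows'' between the blocks may violate the Jordan identities.

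\item We hike arrows of both kinds (\S\ref{hiking}). Jordan arrows are rescaled by means of the Peirce decomposition. The others are rescaled by using the freedom in lifting a Jordan substitution to the free associative algebra.

\item The hiking operators have bounded order as differential operators. This yields an extension theorem for linear functionals (Theorem~\ref{ext}), which produces the required finite dimensional quotients.

\item A single induction, on the dimensions of rings of characteristic coefficients, gives the chain condition, representability and rationality.
\end{itemize}

Throughout, $F$ is an infinite field of characteristic $\neq2$, and Jordan algebras need not have a unit. \textbf{Affine} means finitely generated. A Jordan algebra is \textbf{PI} if it satisfies an identity which fails in some special Jordan algebra. Two algebras are \textbf{PI-equivalent} if they have the same identities, in any number of variables. A \textbf{T-ideal} of a relatively free algebra is an ideal invariant under all endomorphisms.

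\subsection{Representability}

A Jordan $F$-algebra is \textbf{representable} if it embeds in a finite dimensional Jordan algebra over an extension field of $F$. We prove the following results.

\begin{thm}\label{main}
Every affine Jordan PI-algebra over $F$ is PI-equivalent to a finite dimensional Jordan $F$-algebra. In particular, every relatively free affine Jordan PI-algebra over $F$ is representable.
\end{thm}

\begin{thm}\label{specht}
Every relatively free affine Jordan PI-algebra over $F$ satisfies the ACC on T-ideals.
\end{thm}

\begin{thm}\label{hilb}
The multigraded Hilbert series of every relatively free affine Jordan PI-algebra over $F$ is a rational function.
\end{thm}

\begin{rem}
For associative algebras, the first two theorems are due to Kemer \cite{Ke} and the third to Belov \cite{B1}; for Noetherian base rings see \cite{B3,BRV5,BRV}. For Jordan algebras, Theorem~\ref{specht} in characteristic $0$ is due to Vais and Zelmanov \cite{VZ}. The closest earlier result to Theorems~\ref{main} and~\ref{hilb} is that of Belov \cite{B2}, who obtained them in characteristic $0$ under the additional hypothesis that the algebra satisfies all the identities of some finite dimensional Jordan algebra. Theorem~\ref{main} shows that this hypothesis always holds. We do not use the results of \cite{VZ} or \cite{B2}.
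\end{rem}

\subsection{Overview of the proof}

In \S\ref{prel} we translate T-ideals into ``stable'' left ideals of a free associative algebra, and cover them by finitely many families of triangular representations, called branches. In \S\ref{canon} we cut the contribution of one branch into layers. In \S\ref{hiking} we show that each layer absorbs a large ring of characteristic coefficients. In \S\ref{closed} we deduce that a stable subspace of a layer agrees with a Noetherian module, up to an error which is covered by smaller branches. The induction is carried out in \S\ref{concl}.

Several ideas are borrowed. Hiking, and the language of branches and arrows, come from \cite{BRV5,BRV}. Absorption of characteristic coefficients by alternating polynomials goes back to Razmyslov. Making symmetric functions act on identities, in order to apply the Hilbert basis theorem, is the method of Krasilnikov for triangular Lie algebras, described in \cite{Dr}. Our induction is modeled on Kemer's, cf.~\cite{BKR}, but it uses neither the Kemer index nor Kemer polynomials.

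\section{Preliminaries to the proof of Theorems \ref{main}--\ref{hilb}}\label{prel}

Until \S\ref{final}, $F$ is algebraically closed. We fix a relatively free Jordan PI-algebra $A$ with free generators $x_1,\dots,x_d$. For a Jordan algebra $B$, we write $B^\sharp$ for $B$ with a unit adjoined, and $B_K$ for $K\otimes_F B$.

\subsection{Review of Jordan modules}

A \textbf{module} over $B$ is a Jordan bimodule. Equivalently, it is a left module over the unital universal multiplication envelope $U(B)$, which is generated by the operators $R_a$, $a\in B$. We put $R_1=1$. In $U(B)$ one has
\begin{equation}\label{jord}
R_{(ab)c}=R_{ab}R_c+R_{bc}R_a+R_{ca}R_b-R_aR_cR_b-R_bR_cR_a .
\end{equation}
Hence $U:=U(A)$ is generated by the $R_{x_i}$ and the $R_{x_ix_j}$.

\begin{thm}[Medvedev \cite{Me}]
The universal multiplication envelope of an affine Jordan PI-algebra is a PI-algebra.
\end{thm}

We also use the following classical facts \cite{Ja}. The radical of a finite dimensional Jordan algebra acts as zero on every irreducible module. The quotient by the radical is semisimple, i.e., a direct sum of unital simple algebras. Up to isomorphism there are finitely many semisimple algebras $S$ of each dimension, and each $U(S)$ is finite dimensional and semisimple.

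Write $S=S_1\oplus\dots\oplus S_r$ with $S_a$ simple with unit $e_a$. Then $S^\sharp=S_0\oplus S$, where $S_0=Fe_0$ and $e_0=1-\sum_{a\geq1}e_a$. The Peirce spaces of an $S$-module relative to $e_0,\dots,e_r$ are submodules. They are indexed by unordered pairs $\omega=\{a,b\}$, possibly with $a=b$, which we call \textbf{types}. On a module of type $\{a,b\}$, the element $\sum\la_ce_c$ acts as the scalar $(\la_a+\la_b)/2$. For $c\ge1$, the ideal $S_c$ acts nontrivially on a nonzero module of this type exactly when $c\in\{a,b\}$. Every irreducible module has a single type.

\begin{lem}\label{ker}
Let $B$ be generated by $b_1,\dots,b_d$, and let $E$ be a $B$-module. The largest ideal of $B$ acting as zero on $E$ is the kernel of the linear map
$$b\mapsto(R_b,R_{bb_1},\dots,R_{bb_d})\in\End(E)^{d+1}.$$
\end{lem}
\begin{proof}
If $R_b=0$ on $E$, then by \eqref{jord} the elements $c$ with $R_{bc}=0$ form a subalgebra. So the kernel consists of those $b$ with $R_b=R_{bc}=0$ for all $c\in B$. This is an ideal, again by \eqref{jord}.
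\end{proof}

\subsection{Review of associative PI-theory}

We need five standard results. For the first four, see \cite{BKR,Ro}.

\begin{enumerate}
\item[(A1)] (Razmyslov--Kemer--Braun) The Jacobson radical of an affine PI-algebra over $F$ is nilpotent. Also, the irreducible modules of such an algebra have bounded finite dimension.

\item[(A2)] (Shirshov) Let $M$ be an affine $F$-algebra of matrices over a field $K$. There is a finite subset of $M$ with this property: if the eigenvalues of its elements are integral over an affine subalgebra $C\subseteq K$, then $CM$ is a finite $C$-module. In that case the eigenvalues of all elements of $M$ are integral over $C$.

\item[(A3)] (Rowen, Kaplansky) A semiprime PI-ring whose center is a field is simple and finite dimensional over its center.

\item[(A4)] (Razmyslov, Amitsur) Let $Q$ be a central simple algebra, spanned over its center by a subring $M$. There is a nonzero central element $h$ such that $hc^n\in M$ for all $n\ge0$, whenever $c$ is a characteristic coefficient of the left multiplication on $Q$ by an element of $M$. (Take a nonzero value on $M$ of a multilinear central polynomial which alternates in $\dim Q$ of its variables.)

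\item[(A5)] (Lewin \cite{Le}) Let $P,Q$ be ideals of a free associative algebra $\CF$ on a vector space $X$. Then $PQ$ is the kernel of the natural homomorphism
$$\CF\to\begin{pmatrix}\CF/P&\CF/P\otimes X\otimes\CF/Q\\0&\CF/Q\end{pmatrix}.$$
\end{enumerate}

We use (A5) as follows. Suppose that each of $P,Q$ is the intersection of the annihilators of a family of finite dimensional modules. Then $PQ$ is the intersection of the annihilators of the extensions with submodule in the first family and quotient in the second. Indeed, for modules $E,E'$, an element of $\End E\otimes X\otimes\End E'$ is zero if it vanishes under every substitution $X\to\Hom(E',E)$.

\subsection{Substitutions and stable ideals}

Let $\CF=F\{X_1,\dots,X_m\}$ be the unital free associative algebra. Map it onto $U$ by sending the $X_l$ to the $R_{x_i}$ and the $R_{x_ix_j}$, and let $\CI$ be the kernel.

\begin{defn}
A \textbf{family of substitutions} is a pair of homomorphisms
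$$\varphi_u:A\to A[u],\qquad\psi_u:\CF\to\CF[u],$$
where $u=(u_1,\dots,u_n)$ are commuting indeterminates, such that both maps are the identity at $u=0$, and $\psi_u$ lifts the map $U\to U[u]$ induced by $\varphi_u$. We write $\psi_u=\sum_\alpha u^\alpha D_\alpha$.

An \textbf{operator} is a formal linear combination of words in the $D_\alpha$ (taken from any families) and in the left multiplications by elements of $\CF$. It has \textbf{order} $\le b$ if $\sum|\alpha|\le b$ in each of its words. A subspace of a space on which the operators act is \textbf{stable} if they preserve it.
\end{defn}

Any $\varphi_u$ which is the identity at $u=0$ belongs to a family, and $\psi_u(X_l)$ can be changed by any element of $\CI[u]$ without constant term. Over formal power series $\psi_u$ is invertible, and the coefficients of its inverse are again operators. Since $F$ is infinite, a subspace preserved by $\psi_u$ for a Zariski dense set of $u\in F^n$ is preserved by every $D_\alpha$.

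The $U$-module $A^\sharp$ is generated by $1$, and its submodules are its ideals. For a T-ideal $\CJ$ of $A$ we put
\begin{equation}\label{gamma}
\Gamma(\CJ)=\{f\in\CF: f\cdot1\in\CJ\},\qquad\text{so that}\quad \CF/\Gamma(\CJ)\cong A^\sharp/\CJ .
\end{equation}
This left ideal contains $\CI$ and determines $\CJ$. It is stable, since $\psi_u(f)\cdot1=\varphi_u(f\cdot1)$.

\subsection{Branches}

\begin{defn}
A \textbf{branch} $\tau=(S;\rho_0,\dots,\rho_s)$, of \textbf{length} $s$, consists of a finite dimensional semisimple homomorphic image $S$ of $A$ (possibly $0$) and irreducible $S$-modules $\rho_i$, such that each simple ideal of $S$ acts nontrivially on some $\rho_i$.

A tuple $x\in S^d$ defines a homomorphism $x:A\to S$, which makes $\rho_i$ an $\CF$-module $\rho_i^x$. A \textbf{$\tau$-module} is the space $\rho_0\oplus\dots\oplus\rho_s$, on which each $X_l$ acts by a block upper triangular matrix with diagonal blocks $\rho_i^x(X_l)$. Here $x$ and the blocks above the diagonal are arbitrary.

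A \textbf{cover} is a finite set $\CB$ of branches. We write $\id(\CB)$ for the intersection of the annihilators of all $\tau$-modules, $\tau\in\CB$.
\end{defn}

The ideal $\id(\CB)$ is stable, since the pullback of a $\tau$-module along $\psi_u$, for $u\in F^n$, is a $\tau$-module with $x$ replaced by $x\circ\varphi_u$.

\begin{lem}\label{cover}
\textup{(i)} Every nonzero $\CF$-module of dimension $\le n$ whose composition factors are $U$-modules is a $\tau$-module, with $x$ surjective, for one of finitely many branches $\tau$ depending only on $n$.

\textup{(ii)} There is a cover $\CB$ with $\id(\CB)\subseteq\CI$.
\end{lem}
\begin{proof}
(i) Let $S$ be the quotient of $A$ by the largest ideal acting as zero on the composition factors. Lemma~\ref{ker} gives $\dim S\le(d+1)n^2$. The radical of $S$ acts as zero on these factors, so $S$ is semisimple. Now split a composition series as a flag of vector spaces.

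(ii) Let $P$ be the intersection of the annihilators in $\CF$ of the irreducible $U$-modules. By Medvedev's theorem and (A1), some $P^n$ lies in $\CI$. By repeated use of (A5), $P^n$ is an intersection of annihilators of modules of bounded dimension whose composition factors are $U$-modules. Apply (i).
\end{proof}

\begin{notation}\label{not}
Given a branch $\tau$, let $O$ be the ring of polynomial functions on $S^d$, let $K$ be its field of fractions, and let $\xi:A\to S_K$ be the generic tuple. The image of $\xi$ spans $S_K$. We write $\rho_i$ also for $\rho_i^\xi$. Let
$$\pi:\CF\to\End(\rho_0\oplus\dots\oplus\rho_s)\otimes O[Y]$$
be the generic $\tau$-module, whose entries $Y$ above the diagonal are indeterminates. Its kernel is $\id(\{\tau\})$. Let $M$ be the image of $U$ in $\prod_{a=0}^r\End_K((S_a)_K)$. By Burnside's theorem, $KM$ is this whole product.

Let $\hC$ be the integral closure in $K$ of the algebra generated by the characteristic coefficients of all $\rho_i(f)$, $f\in\CF$. By (A2), $\hC$ is the integral closure in $K$ of an affine subalgebra. Hence $\hC$ is affine, and $\hC\subseteq O$. We define $\dim\tau$ to be the Krull dimension of $\hC$.
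\end{notation}

A family acts on $O$ by $(\varphi_u^*c)(x)=c(x\circ\varphi_u)$. We call a subspace of $O$ \textbf{stable} if it is preserved by the coefficients of every $\varphi_u^*$. The ring $\hC$ is stable, since $\varphi_u^*$ maps characteristic coefficients to characteristic coefficients for each $u\in F^n$.

\begin{lem}\label{fin}
For an affine subalgebra $C\subseteq\hC$, the following are equivalent:
\textup{(a)} $CM$ is a finite $C$-module;
\textup{(b)} so is $C\xi(A)$;
\textup{(c)} so is each $C\rho_i(\CF)$;
\textup{(d)} so is $\hC$.
When these hold, $C\pi(\CF)$ is a finite $C$-module.
\end{lem}
\begin{proof}
(a) implies (b), since $\xi(A)\subseteq M\cdot1$ in $S_K^\sharp$.

Assume (b), and let $b_1,\dots,b_n$ span $C\xi(A)$. By \eqref{jord}, modulo shorter products, a product of the $R_{b_i}$ changes sign when two factors at distance two are interchanged. Hence products of length $>2n$ are combinations of shorter ones. This gives (a) and (c).

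(c) implies (b): apply Lemma~\ref{ker} to the $S_K$-module $\bigoplus\rho_i$, on which no nonzero ideal acts as zero. Finally (c) and (d) are equivalent by (A2).

The blocks of $\pi(f)$ are sums of expressions $\rho_{i_0}(f_0)Y'\rho_{i_1}(f_1)Y''\cdots$ with $i_0<i_1<\cdots$, where $Y',Y'',\dots$ are blocks of the matrices $\pi(X_l)$. So the last assertion follows from (c).
\end{proof}

\subsection{The underlying approach}

We compare branches by the pair (dimension, length), in lexicographic order. A \textbf{subbranch} of $\tau$ is given by a nonempty proper subsequence of $\rho_0,\dots,\rho_s$, with $S$ replaced by the sum of those simple ideals which still act nontrivially. Subbranches of $\tau$ are smaller than $\tau$.

\begin{defn}
Fix a cover $\CB$ and a branch $\tau\in\CB$. A \textbf{lower ideal} is an ideal $\id(\CB')$, where $\CB'$ is obtained from $\CB$ by replacing $\tau$ with finitely many smaller branches.
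\end{defn}

The intersection of two lower ideals is a lower ideal. There is no infinite sequence of replacements $\CB\mapsto\CB'$, by K\"onig's lemma. So we may argue by induction on covers, starting from the empty cover, for which $\id(\emptyset)=\CF$. We keep $\CB$, $\tau$ and Notation~\ref{not} fixed through \S\ref{closed}.

\section{The Canonization Theorem}\label{canon}

\begin{thm}[Canonization Theorem]\label{can}
There is a chain of stable left ideals
$$\CN_0\supseteq\CN_1\supseteq\dots\supseteq\CN_q=\id(\CB),$$
where $\CN_0$ is a lower ideal, together with the following data for each $j<q$.
\begin{enumerate}
\item A finite torsion-free $O$-module $G_j$ on which the operators act. Left multiplications act $O$-linearly, and $\psi_u(cw)=\varphi_u^*(c)\psi_u(w)$ for $c\in O$, $w\in G_j$.
\item A map $\sigma_j:\CN_j\to G_j$ with kernel $\CN_{j+1}$, which commutes with the operators and is the composite of $\pi$ with an $O$-linear map $O\pi(\CN_j)\to G_j$.
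\end{enumerate}
\end{thm}

We call $G_j$ a \textbf{layer}. Its explicit description, given below, is needed for hiking.

\subsection{The corner}

Let $\CN_0$ be the lower ideal obtained by replacing $\tau$ with all its subbranches. It contains $\id(\CB)$, since a module for a subbranch is a direct summand of a $\tau$-module.

The $(i,j)$ block of $\pi(f)$ is a sum of terms indexed by the chains $i=i_0<\dots<i_l=j$. The term of a chain is also computed in the subbranch defined by that chain. So for $f\in\CN_0$ only the full chain $0<1<\dots<s$ contributes. Thus $\pi(f)$ has only one nonzero block, the corner
$$\sigma(f)(x;Y_1,\dots,Y_s)\in\Hom(\rho_s,\rho_0).$$
Here $Y_i\in H_i^m$, with $H_i=\Hom(\rho_i,\rho_{i-1})$, lists the $(i-1,i)$ blocks of $X_1,\dots,X_m$. We identify $Y_i$ with the derivation $\CF\to H_i$ having these values on the generators:
$$Y_i(fg)=\rho^x_{i-1}(f)Y_i(g)+Y_i(f)\rho^x_i(g).$$

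Let $\CH$ be the $O$-module of functions $w(x;Y_1,\dots,Y_s)$ with values in $\Hom(\rho_s,\rho_0)$ which are polynomial in $x$ and linear in each $Y_i$. The operators act on $\CH$ by
\begin{equation}\label{act}
(fw)(x;Y)=\rho_0^x(f)\,w(x;Y),\qquad(\psi_uw)(x;Y)=w(x\circ\varphi_u;Y\circ\psi_u).
\end{equation}
The map $\sigma:\CN_0\to\CH$ commutes with them, and its kernel is $\id(\CB)$.

If $Y_i$ is an inner derivation, conjugation by a unipotent matrix with one off-diagonal block replaces $Y_i$ by $0$. This changes neither the other $Y_j$ nor a matrix supported in the corner. Hence $\sigma(f)$ vanishes whenever some $Y_i$ is inner.

\subsection{Arrows and their weights}

We now work over $K$, at the point $\xi$. Let $\Der_i=K\otimes H_i^m$, and consider
$$\Inn_i\subseteq\Der_i^J\subseteq\Der_i ,$$
where $\Inn_i$ consists of the inner derivations and $\Der_i^J$ of the derivations which vanish on $\CI$. We shall refine this chain.

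Let $\fm$ be the kernel of $\xi:A_K\to S_K$, and let $\fm_2$ be the ideal generated by $\fm\fm$. Then $V=\fm/\fm_2$ is an $S_K$-module, with Peirce decomposition $V=\bigoplus_\omega V_\omega$.

Any $Y\in\Der_i^J$ defines an $A_K$-module $E_Y$ with submodule $\rho_{i-1}$ and quotient $\rho_i$. For $a\in\fm$, the operator $R_a$ maps $E_Y$ into $\rho_{i-1}$ and kills $\rho_{i-1}$, and it is given by $y(a):=Y(R_a)$. Since $U(S_K)$ is semisimple, $Y$ is inner if and only if $y=0$ on $\fm$. By \eqref{jord}, on $E_Y$ we have
\begin{equation}\label{two}
R_{(ab)c}=R_{(ac)b}=R_{ab}R_c\qquad(a,b\in\fm,\ c\in A_K).
\end{equation}
Therefore $\{a\in\fm:y(a\fm)=0\}$ is an ideal containing $\fm\fm$. So $y_2(a,b):=y(ab)$ is a bilinear map on $V$. If $y_2=0$, then \eqref{two} and Lemma~\ref{ker} show that $\fm_2$ acts as zero, so $y$ is a linear map on $V$.

Starting from $\Der_i^J$, impose one after another, in a fixed order, the conditions $y_2(V_\omega,V_{\omega'})=0$, and then the conditions $y(V_\omega)=0$. This gives a descending chain ending at $\Inn_i$.

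\begin{defn}
The nonzero successive quotients in this chain are the \textbf{Jordan arrows} at position $i$. The \textbf{weight} of such an arrow is the list $(\omega,\omega')$ or $(\omega)$ appearing in the condition imposed at that step. The quotient $\Der_i/\Der_i^J$, if nonzero, is the \textbf{foreign arrow} at position~$i$.
\end{defn}

The same filtration is defined at any tuple which generates $S_K$, and it commutes with extension of the field.

\begin{lem}\label{nat}
Specialize a family at $u\in K^n$, obtaining $(\varphi,\psi)$, and suppose that $\xi\circ\varphi$ generates $S_K$. Then $Y\mapsto Y\circ\psi$ maps each term of the filtration at $\xi$ into the corresponding term at $\xi\circ\varphi$.

If $\xi\circ\varphi=\xi$ and $\varphi$ acts on each $V_\omega$ as a scalar $\kappa_\omega$, then $\psi$ acts on a Jordan arrow as the product of the $\kappa_\omega$ over its weight.
\end{lem}
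\begin{proof}
Inner derivations go to inner derivations, and $\psi(\CI)\subseteq K\CI$. Let $\fm'$ and $V'$ correspond to $\xi\circ\varphi$. Then $\varphi(\fm')\subseteq\fm$, and the induced map $V'\to V$ is a map of $S_K$-modules, so it respects types. The maps $y,y_2$ for $Y\circ\psi$ are the pullbacks of those for $Y$. Both assertions follow, since a Jordan arrow embeds in the space of maps on $V_\omega\times V_{\omega'}$, or on $V_\omega$.
\end{proof}

The next lemma says that a branch cannot reach a new simple component unless the weight records this.

\begin{lem}\label{exit}
Suppose that $\Sigma\subseteq\{0,\dots,r\}$ meets the type of $\rho_i$ but not the type of $\rho_{i-1}$. Then the weight of each Jordan arrow at position $i$ contains a type $\{a,b\}$ with $a\in\Sigma$ and $b\notin\Sigma$.
\end{lem}
\begin{proof}
Let $Y$ represent a nonzero element of the arrow. Let $\bar A$ be the quotient of $A_K$ by the largest ideal in $\fm$ acting as zero on $E_Y$. By \eqref{two} and Lemma~\ref{ker}, the image $\bar\fm$ of $\fm$ is nil. So $\sum_{a\in\Sigma}e_a$ lifts to an idempotent $e\in\bar A^\sharp$. The operator $R_e$ is $0$ on $\rho_{i-1}$, and is $\frac12$ or $1$ on $\rho_i$. Thus $E_Y$ is the sum of two eigenspaces of $R_e$, one of which is $\rho_{i-1}$.

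Let $B$ be the sum of the Peirce $0$- and $1$-spaces of $\bar A$ relative to $e$. By the Peirce rules, $B$ is a subalgebra, and its elements preserve both eigenspaces. Hence $y$ vanishes on $B\cap\bar\fm$.

If the assertion fails, then for each $\omega$ in the weight, the image of $V_\omega$ in $\bar\fm/\bar\fm_2$ is represented by elements of $B\cap\bar\fm$. Then $Y$ satisfies the next condition in the chain, a contradiction.
\end{proof}

\subsection{Conclusion of the proof of the Canonization Theorem}

Let $\CE=\Der_1\otimes_K\dots\otimes_K\Der_s$, and let $\CE_0$ be spanned by the tensors having an inner factor. (If $s=0$, then $\CE=K$ and $\CE_0=0$.) List the $s$-tuples of arrows, one arrow at each position, in lexicographic order. This gives a chain $\CE_0\subset\dots\subset\CE_q=\CE$ in which each $\CE_{j+1}/\CE_j$ is the tensor product of one such tuple. Put
$$\CH_j=\{w\in\CH:w(\xi;\CE_j)=0\},\qquad G_j=\CH_j/\CH_{j+1},\qquad\CN_j=\sigma^{-1}(\CH_j).$$
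This agrees with the earlier definition of $\CN_0$, and
\begin{equation}\label{layer}
G_j\subseteq\Hom_K\bigl(\CE_{j+1}/\CE_j,\ K\otimes\Hom(\rho_s,\rho_0)\bigr).
\end{equation}

It remains to show that $\CH_j$ is stable. This is clear for left multiplications. Given a family, the map $x\mapsto x\circ\varphi_u$ has Jacobian $1$ at $u=0$, so it is dominant for all $u$ in a dense open subset of $F^n$. For such $u$, the map $\varphi_u^*$ extends to a field embedding $K\to K$ which takes $\xi$ to $\xi\circ\varphi_u$. Consequently any $w\in\CH_j$ kills the $j$-th term of the filtration at $\xi\circ\varphi_u$. By \eqref{act} and Lemma~\ref{nat}, $\psi_uw\in\CH_j$. \qed

\section{The Hiking Theorem}\label{hiking}

Fix a layer $G=G_j$. It comes with one arrow at each position $1,\dots,s$.

\begin{defn}
An $O$-linear endomorphism of $G$ is \textbf{realized} (in order $b$) if it is induced by an operator (of order $\le b$). An affine subalgebra $C\subseteq\hC$ is \textbf{absorbed} if there are a number $b$ and an injective $O$-linear map $\Phi:G\to G$ such that $\Phi c$ is realized in order $b$ for every $c\in C$.
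\end{defn}

\begin{thm}[Hiking Theorem]\label{hik}
There is a stable absorbed subalgebra $C$ over which $\hC$ is a finite module.
\end{thm}

The field $F$ is absorbed. Composing operators shows that the product of two absorbed subalgebras is absorbed. So the union $\CC$ of all absorbed subalgebras is a subalgebra, and each of its finite subsets lies in an absorbed subalgebra.

The proof has three stages. The first shows that central elements have eigenvalues integral over $\CC$. It allows substitutions whose coefficients have been absorbed already. This matters because a central element of $M$ cannot in general distinguish between small components in the presence of a large one. The second stage passes from central elements to all of $M$, and the third achieves stability.

\subsection{First stage of hiking}

The center of $KM$ is $K^{r+1}$.

\begin{lem}\label{stage1}
Let $C$ be absorbed, let $0\ne\delta\in C$, and let $\theta=(\la_0,\dots,\la_r)\in K^{r+1}$. If $\delta\theta^n\in CM$ for all $n\ge1$, then each $\la_a$ is integral over $\CC$.
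\end{lem}
\begin{proof}
By Lemma~\ref{fin}, $\hC M$ is finite over $\hC$. So $\hC[\theta]$ is finite over $\hC$, and $\la_a\in\hC$ for all $a$. Also $\delta\la_0^n\in C$ for all $n$, so $\la_0$ is integral over $C$. We must treat $a\ge1$.

\smallskip
\emph{Step 1: scalars on Peirce spaces.}
Applying $\delta\theta^n$ to $1\in S_K^\sharp$, we find $z_n\in C\otimes A^\sharp$ whose image in $S_K^\sharp$ is $\delta\sum\la_a^ne_a$. We take $z_0=\delta\otimes1$. On an $S_K$-module of type $\{a,b\}$, the element $R_{z_i}R_{z_j}+R_{z_j}R_{z_i}-R_{z_iz_j}$ acts as $\delta^2(\la_a^i\la_b^j+\la_a^j\la_b^i)/2$.

For a symmetric polynomial $g$ in two variables over $F$, write $g(\omega)=g(\la_a,\la_b)$ when $\omega=\{a,b\}$. Taking linear combinations, we obtain $\Theta_g\in C\otimes U$ which acts on modules of type $\omega$ as $\delta^2g(\omega)$.

Put $z=z_1$ and $\Delta=4(R_{z^2}-R_z^2)$. Then $\Delta$ acts on modules of type $\{a,b\}$ as $\delta^2(\la_a-\la_b)^2$.

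\smallskip
\emph{Step 2: rescaling the Jordan arrows.}
Let $B=A_K/\fm_2$, so that $VV=0$ and $B/V=S_K$. We claim that $\Delta$ is a derivation of $B$ with values in $V$.

In the associative algebra $K[z]\subseteq B^\sharp$, write $z=\sum_\mu\mu f_\mu+v$, with distinct scalars $\mu$, orthogonal idempotents $f_\mu$ of sum $1$, and $v\in V$. The $f_\mu$ are central modulo $V$, so the Peirce spaces $B_{\mu\nu}$ with $\mu\ne\nu$ lie in $V$. On these, $\Delta$ acts as $(\mu-\nu)^2$. For $b\in B_{\mu\mu}$, both $z^2b$ and $z(zb)$ equal $\mu^2b+2\mu vb$, so $\Delta b=0$. Now a product of two diagonal elements is diagonal, multiplication by a diagonal element preserves each $B_{\mu\nu}$, and a product of two off-diagonal elements is $0$. The claim follows.

Since $\Theta_g$ acts on $V$ as a module endomorphism, $\Theta_g\Delta$ is also a derivation $B\to V$. Hence, for $t\in F$, the substitution
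\begin{equation}\label{subst}
x_k\mapsto x_k+t\,\Theta_g\Delta x_k\qquad(1\le k\le d)
\end{equation}
induces the endomorphism $1+t\Theta_g\Delta$ of $B$. It fixes $\xi$, and it acts on $V_\omega$, for $\omega=\{a,b\}$, as
\begin{equation}\label{kappa}
\kappa_\omega=1+t\,\delta^4(\la_a-\la_b)^2g(\omega).
\end{equation}

\smallskip
\emph{Step 3: rescaling the foreign arrows.}
Let $\iota=(\iota_1,\dots,\iota_m)\in\CI^m$. Sending $Y\in\Der_i$ to the derivation $X_l\mapsto Y(\iota_l)$ induces an endomorphism $\beta_i(\iota)$ of $\Der_i/\Der_i^J$, linear in $\iota$.

The matrix entries of $Y(h)$, for $h\in\CI$, span the dual of $\Der_i/\Der_i^J$. Moreover
$$Y(fhf')=\rho_{i-1}(f)\,Y(h)\,\rho_i(f'),$$
and $\rho_{i-1}(\CF)$ and $\rho_i(\CF)$ span full matrix algebras over $K$. So the $\beta_i(\iota)$ span all endomorphisms of $\Der_i/\Der_i^J$ over $K$. Since $F$ is infinite, we can fix $\iota$ such that every $\beta_i=\beta_i(\iota)$ is invertible.

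\smallskip
\emph{Step 4: the hiking operator.}
Write $\Theta_g\Delta x_k=\sum_h c_{kh}a_h$, and lift $\Theta_g$ to $\sum_hc'_hf_h$, where $c_{kh},c'_h\in C$, $a_h\in A$ and $f_h\in\CF$. Choose a family $(\varphi_u,\psi_u)$ with $\varphi_u(x_k)=x_k+\sum_hu_{kh}a_h$. Enlarge it to the family
$$\psi_{u,u'}(X_l)=\psi_u(X_l)+\sum_hu'_h\,\iota_lf_h ,$$
with coefficients $D_{\alpha,\alpha'}$.

Specialize $u=tc$ and $u'=t'c'$, where $t,t'\in F$. The underlying Jordan substitution is \eqref{subst}, which fixes $\xi$. So by \eqref{act} and \eqref{layer},
\begin{equation}\label{spec}
\sum_{\alpha,\alpha'}t^{|\alpha|}t'^{|\alpha'|}c^\alpha c'^{\alpha'}D_{\alpha,\alpha'}
\end{equation}
acts on $G$ through the tensor product of the maps induced on the arrows. On a Jordan arrow, this map is the product of the scalars \eqref{kappa} over its weight, by Lemma~\ref{nat}. On a foreign arrow at position $i$, it is
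$$\gamma_i(t)+t'\delta^2g(\omega_i)\beta_i,$$
where $\omega_i$ is the type of $\rho_i$ and $\gamma_i(t)$ does not depend on $t'$.

Let $n'$ be the number of foreign arrows of $G$. Let $n$ be the number of types $\{a,b\}$ with $\la_a\ne\la_b$ in the weights of the Jordan arrows of $G$, counted with multiplicity. Let $\Omega$ be the multiset consisting of these $n$ types, the $n'$ types $\omega_i$ at the foreign positions, and the type $\omega_0$ of $\rho_0$.

Take the coefficient of $t^nt'^{n'}$ in \eqref{spec}; this eliminates the $\gamma_i(t)$. Then apply the left multiplication by $\sum c_h'f_h$, which acts as $\delta^2g(\omega_0)$. Finally apply a map $\Phi$ which witnesses that $C$ is absorbed, in order $b$ say. The result is a sum of terms
$$(\Phi c'')\circ f_h\circ D_{\alpha,\alpha'},\qquad c''\in C,\quad|\alpha|=n,\quad|\alpha'|=n',$$
so it is realized in order $b+n+n'$. By the computation above it equals
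$$\Phi'\cdot\prod_{\omega\in\Omega}g(\omega).$$
Here $\Phi'$ is the product of $\Phi$, the map induced by the $\beta_i$, and a nonzero scalar. Thus $\Phi'$ is injective and independent of $g$.

\smallskip
\emph{Step 5: integrality.}
As $g$ varies, the products $\prod_\Omega g(\omega)$ span a unital subalgebra of $\hC$. By Step 4, its affine subalgebras are absorbed. Since $F$ is infinite, it contains the coefficients of the polynomials
$$\prod_{\{a,b\}\in\Omega}(\zeta-\la_a-\la_b)\qquad\text{and}\qquad\prod_{\{a,b\}\in\Omega}(\zeta-\la_a\la_b)$$
in $\zeta$. Hence $\la_b$ is integral over $\CC$ whenever $b$ occurs in a type belonging to $\Omega$.

Given $a\ge1$, let $\Sigma=\{b:\la_b=\la_a\}$. It suffices to show that some type in $\Omega$ meets $\Sigma$. By the definition of a branch, some $\omega_i$ meets $\Sigma$; take $i$ minimal. If $i=0$, or if the arrow at position $i$ is foreign, then $\omega_i\in\Omega$. Otherwise Lemma~\ref{exit} gives a type $\{b,b'\}$ in the weight of that arrow with $b\in\Sigma$ and $b'\notin\Sigma$. This type belongs to $\Omega$, since $\la_b\ne\la_{b'}$.
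\end{proof}

\subsection{Second stage of hiking}

\begin{lem}\label{stage2}
There is an absorbed subalgebra over which $\hC$ is finite.
\end{lem}
\begin{proof}
Let $K_0$ be the field of fractions of $\CC$. The PI-algebra $K_0M$ is semiprime, since it spans the semisimple algebra $KM$, and its center lies in $K^{r+1}$. Any central element has a multiple $\theta$ by a nonzero element of $\CC$ which lies in $CM$ for some absorbed $C$. Lemma~\ref{stage1}, with $\delta=1$, shows that $\theta$ is algebraic over $K_0$. Thus the center is a finite product of fields. By (A3), $K_0M$ is a finite product of central simple algebras.

Fix $a$, and let $Q=\epsilon K_0M$ be the simple component which acts on $(S_a)_K$, where $\epsilon$ is a central idempotent. Extending scalars from the center of $Q$ to $K$ turns $Q$ into $\End_K((S_a)_K)$. Apply (A4) to $\epsilon M\subseteq Q$, obtaining $h$. Choose an absorbed $C$ and nonzero $\delta_1,\delta_2\in C$ such that $\delta_1\epsilon$ and $\delta_2h^{-1}$ lie in $CM$, where the inverse is taken in $Q$.

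Let $c\in Q$ be a characteristic coefficient of the left multiplication by $\epsilon f$, where $f\in M$. Then
$$\delta_1\delta_2c^n=(\delta_2h^{-1})(\delta_1hc^n)\in CM\qquad(n\geq1).$$
By Lemma~\ref{stage1}, the components of $c$ are integral over $\CC$. Hence so are the eigenvalues of $f$ on $(S_a)_K$.

This holds for all $a$ and $f$. By (A2), there is an absorbed subalgebra $C$ with $CM$ finite over $C$. Lemma~\ref{fin} completes the proof.
\end{proof}

\subsection{Conclusion of the proof of the Hiking Theorem}

Let $C_0$ be given by Lemma~\ref{stage2}. Let $C$ be the set of $c\in\hC$ for which both $\Phi$ and $\Phi c$ are realized, for some injective $O$-linear $\Phi$. By composing such maps, we see that finitely many elements of $C$ admit a common $\Phi$, and that $C$ is a subalgebra containing $C_0$. So $C$ is a finite $C_0$-module. Compose a common $\Phi$ for its module generators with the map which witnesses that $C_0$ is absorbed. This shows that $C$ is absorbed.

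For stability, take $c\in C$ with its map $\Phi$, and a family of substitutions. Write $\varphi_u^*(c)=\sum u^\alpha c_\alpha$, where $c_\alpha\in\hC$. On $G[[u]]$ we have
$$\psi_u\,(\Phi c)\,\psi_u^{-1}=(\psi_u\Phi\psi_u^{-1})\,\varphi_u^*(c).$$
The coefficients $\Phi_\alpha$ of $\psi_u\Phi\psi_u^{-1}$ are $O$-linear and realized, and $\Phi_0=\Phi$. Comparing coefficients, we see that
$$\Phi c_\alpha+\sum_{\beta<\alpha}\Phi_{\alpha-\beta}c_\beta$$
is realized. By induction on $|\alpha|$, there is a realized injective $\Phi'$ such that $\Phi'c_\beta$ is realized for all $\beta<\alpha$. Then $\Phi\Phi'$ and $\Phi\Phi'c_\alpha$ are realized, so $c_\alpha\in C$. \qed

\section{Closed submodules and lower ideals}\label{closed}

We keep the layer $G_j$, and fix $C$, $\Phi$ and $b$ as in Theorem~\ref{hik}. By Lemma~\ref{fin}, $\hF:=C\pi(\CF)$ is a finite $C$-module. So for any stable left ideal $\Gamma\subseteq\CN_j$, the module
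$$W(\Gamma):=C\sigma_j(\Gamma)$$
is finite over $C$. It is stable because $C$ is stable.

If $W'\subseteq W$ are stable $C$-submodules of $G_j$, then the annihilator of $W/W'$ in $C$ is stable. Indeed, $\psi_u$ is a bijection of $(W/W')[[u]]$, semilinear with respect to $\varphi_u^*$.

\subsection{Closed submodules}

\begin{defn}
A linear functional $\la$ on a stable subspace is \textbf{finite} if, for each $n$, the functionals $\la\circ D$ with $D$ of order $\le n$ span a finite dimensional space. A functional on $\CF$ is \textbf{continuous} if it vanishes on a two-sided ideal of finite codimension.
\end{defn}

Continuous functionals are finite. Indeed, by the Leibniz rule, an operator of order $\le n$ maps $P^{n+1}$ into $P$ for any ideal $P$. Since $\CF$ is affine, $P^{n+1}$ has finite codimension if $P$ does. Also, if $\la$ is finite, then so is $\la\circ D$ for every operator $D$.

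\begin{prop}\label{core}
Let $\Gamma\subseteq\CN_j$ be a stable left ideal. There is a stable $C$-submodule $W^\circ\subseteq\sigma_j(\Gamma)$ with the following properties.
\begin{enumerate}
\item $W(\Gamma)/W^\circ$ is a torsion $C$-module.
\item Each finite functional on $\Gamma$ which vanishes on $\Gamma\cap\CN_{j+1}$ agrees on $\Gamma\cap\sigma_j^{-1}(W^\circ)$ with some continuous functional.
\end{enumerate}
\end{prop}
\begin{proof}
Put $N=\sigma_j(\Gamma)$ and $W=W(\Gamma)$. Call a $C$-submodule $W'\subseteq N$ \textbf{closed} if each finite functional on $N$ kills $\fa W'$ for some ideal $\fa\subseteq C$ of finite codimension. Sums of two closed submodules are closed, so there is a largest one, $W^\circ$.

Since $\Phi c$ is realized for all $c\in C$, we have $\Phi W\subseteq N$. Let $\la$ be a finite functional on $N$. The order of the operators realizing the $\Phi c$ is bounded, so the functionals $\la\circ\Phi c$ span a finite dimensional space. Hence the ideal
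$$\fa=\{c\in C:\la(\Phi c\,\Phi W)=0\}$$
has finite codimension. Thus $\Phi^2W$ is closed. Since $\Phi$ is injective, $W/\Phi^2W$ is torsion, which gives (1).

Next we check that $W^\circ$ is stable. For $f\in\CF$, the submodule $fW^\circ$ is closed, since $\la\circ f$ is finite. Given a family and $c\in C$, write $(\varphi_u^*)^{-1}(c)=\sum u^\gamma c_\gamma\in C[[u]]$. On $G_j$ we have
$$c\,D_\alpha=\sum_{\beta\le\alpha}D_\beta\circ c_{\alpha-\beta}.$$
So $W'=\sum_{|\alpha|\le n}D_\alpha W^\circ$ is a $C$-submodule of $N$. Given $\la$, choose $\fa$ of finite codimension such that $\la\circ D_\beta$ kills $\fa W^\circ$ for all $|\beta|\le n$. If $c\in\fa^{n+1}$, then $c_\gamma\in\fa$ for $|\gamma|\le n$. Hence $\la$ kills $\fa^{n+1}W'$. So $W'$ is closed, and $W'\subseteq W^\circ$.

A functional as in (2) induces a finite functional on $N$, which kills some $\fa W^\circ$. Pull its restriction to $W^\circ$ back to the preimage $P$ of $W^\circ$ in $C\pi(\CN_j)\subseteq\hF$. The pullback kills $\fa P$. By the Artin--Rees lemma, it kills $P\cap\fa^n\hF$ for large $n$. So it extends to a functional on the finite dimensional algebra $\hF/\fa^n\hF$. Composing with $\pi$ gives (2).
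\end{proof}

\subsection{Torsion is covered by smaller branches}

\begin{lem}\label{recover}
For any nonzero stable ideal $\fc$ of $C$ and any $n$, there is a lower ideal $\CL$ with $\pi(\CL)\subseteq\fc^n\hF$.
\end{lem}
\begin{proof}
For any finite $C$-module $P$ there is an $l$ with $\bigcap_\fp\fp^lP=0$, where $\fp$ runs over the maximal ideals of $C$; cf.~\cite{EH}. To see this, reduce by primary decomposition to the case where $P$ is coprimary. By Noether normalization, $P$ is then finite and torsion-free over a polynomial ring, so it embeds in a free module over that ring. Thus $\bigcap\mathfrak qP=0$ over the maximal ideals $\mathfrak q$ of the polynomial ring. Take for $l$ a bound on $\dim P/\mathfrak qP$.

Apply this to $P=\hF/\fc^n\hF$. We see that $P$ embeds in the product of the modules
$$E_\fp=\hF/(\fc^n+\fp^l)\hF,\qquad\fp\supseteq\fc,$$
whose dimensions are bounded. On a composition factor of the $\hF$-module $E_\fp$, the ring $C$ acts through $C/\fp=F$. So this factor is irreducible over $\CF$. It is a $U$-module, since $\pi(\CI)$ is strictly triangular. By Lemma~\ref{cover}(i), the nonzero $E_\fp$ are modules for finitely many branches $\tau'$. It remains to prove $\dim\tau'<\dim\tau$ for each of these, since we can then replace $\tau$ by them.

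Let $E_\fp$ be a module for $\tau'=(S';\rho'_0,\dots)$, with surjective $x':A\to S'$. Choose $a_h\in A$ lifting a basis of $S'$, and a family with $\varphi_u(x_k)=x_k+\sum_hu_{kh}a_h$. Then $u\mapsto x'\circ\varphi_u$ is an affine isomorphism onto $(S')^d$. The homomorphism
$$\chi:C\xrightarrow{\ \varphi_u^*\ }C[u]\longrightarrow(C/\fp)[u]=F[u]$$
kills $\fc$, since $\fc$ is stable and lies in $\fp$.

For $f\in\CF$, the element $\pi(f)$ satisfies a monic polynomial $g$ over $C$. For $u\in F^n$, the representation $\pi\circ\psi_u$ is obtained from $\pi$ by an endomorphism of $O[Y]$ extending $\varphi_u^*$. So $\pi(\psi_uf)$ satisfies $\varphi_u^*(g)$. Pass to the composition factor $\rho_i'$. We find that the action of $f$ on $\rho'_i$, at the generic tuple $x'\circ\varphi_u$, satisfies the monic polynomial $\chi(g)$. Its characteristic coefficients are therefore integral over $\chi(C)$. Hence
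$$\dim\tau'\le\dim C/\fc<\dim C=\dim\tau.\qedhere$$
\end{proof}

\begin{prop}\label{lower}
Let $W'\subseteq W$ be stable $C$-submodules of $W(\CN_j)$ with $W/W'$ torsion. Then $\sigma_j(\CN_j\cap\CL)\cap W\subseteq W'$ for some lower ideal $\CL$.
\end{prop}
\begin{proof}
The annihilator $\fc$ of $W/W'$ is nonzero and stable. By the Artin--Rees lemma, choose $n'$ and then $n$ such that
$$W\cap\fc^{n'}W(\CN_j)\subseteq\fc W,\qquad C\pi(\CN_j)\cap\fc^n\hF\subseteq\fc^{n'}\pi(\CN_j).$$
Take $\CL$ from Lemma~\ref{recover}.
\end{proof}

\begin{cor}\label{step}
Let $\Gamma\subseteq\Gamma'\subseteq\CN_j$ be stable left ideals with $W(\Gamma')/W(\Gamma)$ torsion. Then for some lower ideal $\CL$,
$$\Gamma'\cap\CL\subseteq\Gamma+(\Gamma'\cap\CN_{j+1}).$$
\end{cor}
\begin{proof}
Take $W^\circ\subseteq\sigma_j(\Gamma)$ from Proposition~\ref{core}, and apply Proposition~\ref{lower} to $W^\circ\subseteq W(\Gamma')$.
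\end{proof}

\section{Conclusion of the proofs}\label{concl}

Each of the next four statements is proved by induction on the cover $\CB$, and is trivial when $\CB$ is empty. Otherwise we choose $\tau\in\CB$ and use the chain of Theorem~\ref{can}. The ring $C$ and the notation $W(\cdot)$ refer to the layer $G_j$ under discussion.

\subsection{The ascending chain condition}

\begin{thm}\label{acc}
The stable left ideals containing $\id(\CB)$ satisfy the ACC.
\end{thm}
\begin{proof}
Let $\Gamma_1\subseteq\Gamma_2\subseteq\cdots$ be a chain with union $\Gamma$. We show, by descending induction on $j$, that
$$\Gamma\cap\CN_j\cap\CL\subseteq\Gamma_n$$
for some $n$ and some lower ideal $\CL$. For $j=q$ this is clear. Suppose that $n$ and $\CL$ work for $j+1$. Since $C$ is Noetherian, we may increase $n$ so that $W(\Gamma_n\cap\CN_j\cap\CL)=W(\Gamma\cap\CN_j\cap\CL)$. Corollary~\ref{step} gives a lower ideal $\CL'$ such that $n$ and $\CL\cap\CL'$ work for $j$.

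Since $\CN_0$ is a lower ideal, the case $j=0$ gives a lower ideal $\CL$ for which the chain $\Gamma_n\cap\CL$ stabilizes. The chain $\Gamma_n+\CL$ stabilizes by induction on covers. Hence so does $\Gamma_n$.
\end{proof}

\subsection{Extension of functionals}

\begin{thm}\label{ext}
Let $\Gamma$ be a stable left ideal. Every finite functional $\la$ on $\Gamma$ which vanishes on $\Gamma\cap\id(\CB)$ extends to a continuous functional on $\CF$.
\end{thm}
\begin{proof}
We show, by descending induction on $j$, that after subtracting a continuous functional, $\la$ vanishes on $\Gamma\cap\CN_j\cap\CL$ for some lower ideal $\CL$. For $j=q$ this is the hypothesis.

Suppose it holds for $j+1$, and put $\Gamma'=\Gamma\cap\CN_j\cap\CL$. By Proposition~\ref{core}, after a further subtraction $\la$ vanishes on $\Gamma'\cap\sigma_j^{-1}(W^\circ)$. By Proposition~\ref{lower}, this subspace contains $\Gamma'\cap\CL'$ for some lower ideal $\CL'$. This proves the assertion for $j$.

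For $j=0$, the modified functional is finite and vanishes on the intersection of $\Gamma$ with a lower ideal. Apply induction on covers.
\end{proof}

\subsection{Finite dimensional quotients}

Call a stable left ideal \textbf{representable} if it is the largest stable subspace of some left ideal of finite codimension in $\CF$. The intersection of two representable left ideals is representable.

\begin{thm}\label{rep}
Every stable left ideal $\Gamma\supseteq\id(\CB)$ is representable.
\end{thm}
\begin{proof}
We show, by descending induction on $j$, that there are a representable $\Xi\supseteq\Gamma$ and a lower ideal $\CL$ with
\begin{equation}\label{goal}
\Xi\cap\CN_j\cap\CL\subseteq\Gamma .
\end{equation}
For $j=q$ take $\Xi=\CF$. Suppose that $\Xi$ and $\CL$ work for $j+1$. They still do if $\Xi$ is replaced by a smaller representable left ideal containing $\Gamma$. Write $W_\Xi=W(\Xi\cap\CN_j\cap\CL)$, define $W_\Gamma$ likewise, and choose $\Xi$ so that the rank of $W_\Xi$ over $C$ is minimal.

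We claim that $W_\Xi/W_\Gamma$ is torsion. Let $\fp\subset C$ be the kernel of evaluation at a tuple $x\in S^d$ which generates $S$. Every tuple in $S^d$ has the form $x\circ\varphi_u$, for a family chosen as in the proof of Lemma~\ref{recover}. So $\fp$ contains no nonzero stable ideal.

If $W_\Xi/W_\Gamma$ is not torsion, its support is all of $\operatorname{Spec}C$. Then there is a nonzero functional $\ell$ on $W_\Xi$ which kills $W_\Gamma+\fp W_\Xi$. It is finite, since operators of order $\le n$ map $\fp^{n+1}W_\Xi$ into $\fp W_\Xi$. Define a functional on the stable left ideal $\Gamma+(\Xi\cap\CN_j\cap\CL)$ to be $0$ on the first summand and $\ell\circ\sigma_j$ on the second. It is well defined and finite, and it vanishes on $\id(\CB)$. By Theorem~\ref{ext} it extends to a continuous functional $\mu$.

The left ideal $\{f:\mu(\CF f)=0\}$ has finite codimension and contains $\Gamma$. Intersect its largest stable subspace with $\Xi$, obtaining a representable $\Xi'\supseteq\Gamma$. Since $\ell$ kills $\sigma_j(\Xi'\cap\CN_j\cap\CL)$ and $\fp W_\Xi$, it kills $W_{\Xi'}+\fp W_\Xi$. Thus $\fp$ contains the annihilator of $W_\Xi/W_{\Xi'}$. But this annihilator is stable, and it is nonzero by the minimality of the rank. This contradiction proves the claim.

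Corollary~\ref{step} now gives \eqref{goal} for $j$, with a smaller $\CL$. Taking $j=0$, we obtain a lower ideal $\CL$ with $\Xi\cap\CL\subseteq\Gamma$. Hence
$$\Gamma=\Xi\cap(\Gamma+\CL),$$
and $\Gamma+\CL$ is representable by induction on covers.
\end{proof}

\subsection{Hilbert series}

Give each $X_l$ the multidegree of the corresponding monomial $x_i$ or $x_ix_j$. The family $x_k\mapsto(1+u_k)x_k$, lifted so as to rescale each $X_l$, defines a torus action. So all stable subspaces of $\CF$, $O$ and $G_j$ are multigraded, and $\sigma_j$ respects the grading.

\begin{prop}\label{rat}
For every stable left ideal $\Gamma$, the Hilbert series of $\Gamma/(\Gamma\cap\id(\CB))$ is rational.
\end{prop}
\begin{proof}
By induction on covers, this holds for $\Gamma/(\Gamma\cap\CN_0)$. It remains to treat $\sigma_j(\Gamma')$, where $\Gamma'=\Gamma\cap\CN_j$.

The submodule $W^\circ\subseteq\sigma_j(\Gamma')$ of Proposition~\ref{core} is a finite graded $C$-module, so its series is rational by the Hilbert--Serre theorem. Put $\Gamma''=\Gamma'\cap\sigma_j^{-1}(W^\circ)$, a stable left ideal. By Proposition~\ref{lower}, $\Gamma'\cap\CL=\Gamma''\cap\CL$ for some lower ideal $\CL$. So the series of $\sigma_j(\Gamma')/W^\circ\cong\Gamma'/\Gamma''$ is the difference of the series of $\Gamma'/(\Gamma'\cap\CL)$ and $\Gamma''/(\Gamma''\cap\CL)$. Both are rational by induction.
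\end{proof}

\subsection{Proof of Theorems \ref{main}, \ref{specht} and \ref{hilb}}\label{final}

First suppose that $F$ is algebraically closed. By Lemma~\ref{cover}(ii), choose a cover with $\id(\CB)\subseteq\CI$. Each $\Gamma(\CJ)$ of \eqref{gamma} is a stable left ideal containing $\id(\CB)$. So Theorem~\ref{specht} follows from Theorem~\ref{acc}. Theorem~\ref{hilb} follows from Proposition~\ref{rat}, applied to $\CF$ and to $\Gamma(0)$, since $A^\sharp\cong\CF/\Gamma(0)$.

By Theorem~\ref{rep}, $\Gamma(0)$ is the largest stable subspace of a left ideal $Q$ of finite codimension. Then $Q\cdot1$ is an ideal of finite codimension in $A^\sharp$. Put
$$B=A/(A\cap Q\cdot1),$$
and let $\CJ\subseteq A$ be the T-ideal of identities of $B$ in $d$ variables. Since $\CJ\subseteq Q\cdot1$ and $\Gamma(0)\subseteq Q$, we have $\Gamma(\CJ)\subseteq Q$. Hence $\Gamma(\CJ)=\Gamma(0)$, and $\CJ=0$. So $A$ embeds in a direct power of $B$. Since $B$ is also a homomorphic image of $A$, the two algebras are PI-equivalent.

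Now let $F$ be any infinite field of characteristic $\ne2$, with algebraic closure $\bar F$. Identities are preserved under extension of scalars. So $\bar F\otimes A$ is relatively free and PI, and T-ideals of $A$ extend to T-ideals of $\bar F\otimes A$. Thus Theorems~\ref{specht} and~\ref{hilb} descend to $F$. The finite dimensional algebra constructed for $\bar F\otimes A$ is defined over a finite extension of $F$. Regarding this form as an $F$-algebra, we obtain a finite dimensional $F$-algebra $B$ which is PI-equivalent to $A$.

An arbitrary Jordan PI-algebra on $d$ generators is PI-equivalent to the relatively free algebra of rank $d$ in its variety. This proves the first assertion of Theorem~\ref{main}. For the second, generic elements embed $A$ in $B\otimes K'$, where $K'$ is the field of rational functions on $B^d$. \qed

\section{Further applications, and other categories}

Theorem~\ref{main} transfers any statement about the identities of finite dimensional Jordan algebras to all affine Jordan PI-algebras. Here is one instance. Recall that the $n$-th codimension $c_n(J)$ is the dimension of the space of multilinear polynomials of degree $n$, modulo the identities of $J$.

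\begin{cor}
For every affine Jordan PI-algebra $J$ over a field of characteristic $0$, the limit $\lim_{n\to\infty}\sqrt[n]{c_n(J)}$ exists and is an integer.
\end{cor}
\begin{proof}
For finite dimensional $J$ this is a theorem of Giambruno, Shestakov and Zaicev \cite{GSZ}. Apply Theorem~\ref{main}.
\end{proof}

Theorem~\ref{specht} has the following reformulation.

\begin{cor}
Over an infinite field of characteristic $\ne2$, a system of Jordan identities in a bounded number of variables is equivalent to a finite subsystem, provided that it fails in some special Jordan algebra.
\end{cor}
\begin{proof}
Apply Theorem~\ref{specht} to the relatively free affine algebra defined by one identity of the system which fails in a special algebra.
\end{proof}

We have not treated finite base fields or general Noetherian base rings, as \cite{BRV} does in the associative case. Our proof extracts the coefficients $D_\alpha$ from a family of substitutions, and this needs an infinite field. Nor do we claim the Lie analog of Theorem~\ref{main}: Lemma~\ref{exit} and the first stage of hiking both rest on idempotents.

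\end{document}
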